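\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\Db}{\underline{D}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A non-universal singularity at the black hole threshold]{A non-universal singularity with a smooth Cauchy horizon at the threshold of scalar field collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 83C75, 35Q76, 35B44}
\keywords{Einstein-scalar field equations, critical collapse, Cauchy horizons, blow-up limits}

\begin{abstract}
We construct a smooth spherically symmetric solution of the Einstein-scalar field equations with exactly one singular point. Its data are asymptotically flat, and are a $C^\infty$ limit both of dispersing data and of data which form black holes. Every spherically symmetric solution which is regular inside a backward cone occurs as a blow-up limit at the singular point. Thus the black hole threshold does not consist of asymptotically self-similar singularities, which answers a question of Cicortas and Kehle. Moreover, the solution is $C^\infty$ across its entire Cauchy horizon. We obtain it by prescribing the field on the axis and solving outward, with the help of a monotonicity formula.
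\end{abstract}

\maketitle

\section{Introduction}

We consider a real massless scalar field coupled to gravity in $3+1$ dimensions,
\begin{equation}\label{ESF}
{\rm Ric}(g)=2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0,
\end{equation}
in spherical symmetry. In null coordinates the metric and the Hawking mass $m$ are given by
\[
g=-\Omega^2\,du\,dv+r^2d\sigma_{S^2},\qquad 1-\frac{2m}{r}=-\frac{4r_ur_v}{\Omega^2}.
\]
The system is invariant under $(g,\phi)\mapsto(\lambda^{-2}g,\phi-c)$. Since mass scales like length, it is supercritical. Initial data consist of the field $\phi_0(r)$, $r\ge0$, on an outgoing cone with vertex on the axis. We denote by $\calD$ the space of smooth asymptotically flat data defined by the norms
\[
\|\phi_0\|_j=\sup_{r\ge0}\,(1+r)^{2+j}\,|\partial_r^{j+1}(r\phi_0)|,\qquad j=0,1,2,\dots
\]
Such data have finite mass. All data which occur below vanish near the vertex.

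Christodoulou proved that small data disperse \cite{Chr1}, \cite{Chr3}, and that a sufficiently concentrated shell forms a black hole \cite{Chr2}. He also found continuously self-similar naked singularities \cite{Chr4}, and showed that naked singularities are non-generic in a class of rough data \cite{Chr5}. His examples have limited regularity across the past light cone of the singular point. The same is true of their perturbations \cite{Si}, \cite{Zh} and of the vacuum examples \cite{RS}. For fluids, self-similar naked singularities from smooth data were constructed in \cite{GHJ}.

The threshold between dispersion and collapse was explored numerically by Choptuik \cite{Cho}; see \cite{GHM} for a survey. For each family of smooth data that he examined, the threshold solution approached the same discretely self-similar spacetime. Reiterer and Trubowitz \cite{RT} gave a computer assisted construction of such a spacetime in a neighborhood of the past of its singular point. Numerically, its curvature is continuous but not differentiable at the Cauchy horizon \cite{MG}. In $2+1$ dimensions, with a negative cosmological constant, threshold singularities from $C^3$ data were recently obtained in \cite{CC}. In the light of the numerical evidence, Cicortas and Kehle \cite[Section 1.3]{CK} posed the following open problem: \emph{does the black hole formation threshold for \eqref{ESF} consist of asymptotically discretely self-similar naked singularities, and if so, do they all approach one universal solution?}

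We show that the answer is negative, already for smooth data, and that there is no restriction at all on the blow-up limits of a threshold solution. Call a smooth solution on $\{u\le v:\ u,v\in J\}$, where $J$ is an interval, \emph{regular} if $r_u<0<r_v$ and the axis is the line $u=v=\tau$, parametrized by proper time. Its \emph{trace} is the function $f(\tau)=\phi(\tau,\tau)$. We will see that every $f\in C^\infty(J)$ is the trace of exactly one regular solution $S[f]$.

\begin{theorem}\label{main}
There is a $C^\infty$ spherically symmetric solution $(\calM,g,\phi)$ of \eqref{ESF} whose quotient is the half-plane $\{u\le v\}$ with the point $O=(0,0)$ removed,\footnote{So $\calM$ is homeomorphic to $\R^4$ minus a point. The functions $u,v$ are normalized by proper time on the axis. They are not smooth coordinates across the two cones through $O$, where we use others.} with the following properties.

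a) It has no trapped spheres, and it is Minkowskian for $v\le-\frac12$ and for $u\ge\frac12$. Its scalar curvature along the axis satisfies
\[
\limsup_{\tau\uparrow0}\,\tau^2\,|{\rm Scal}(\tau)|=\infty .
\]

b) Its data $\phi_0$ on the cone $\{u=-1\}$ belong to $\calD$. Their maximal development is $\{-1\le u<0\}$, and its future null infinity is incomplete. Thus $\{u=0\}$ is a Cauchy horizon, reaching from $O$ to null infinity, across which the solution is smooth.

c) The data $\phi_0$ are a limit in $\calD$ of data whose developments are globally regular and are Minkowskian for $u\ge\frac12$. They are also a limit in $\calD$ of data whose developments contain trapped spheres.

d) For every $G\in C^\infty((-\infty,0))$ there are $\lambda_i\to0$ and $c_i\in\R$ such that the rescaled solutions $(\lambda_i^{-2}g,\phi-c_i)$, in the coordinates $(u/\lambda_i,v/\lambda_i)$, converge to $S[G]$ smoothly on compact subsets of $\{u\le v<0\}$.
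\end{theorem}

A development with a trapped sphere contains a black hole \cite{Chr2}, \cite{Daf}, so part c) places $\phi_0$ on the threshold. The limits in part d) include Minkowski space, the interiors of Christodoulou's solutions (take $G=-k\log|\tau|$), and discretely self-similar solutions of every period (take $G$ periodic in $\log|\tau|$). Part b) shows that strong cosmic censorship for smooth one-ended data needs a genericity assumption even in its weakest form, which only excludes $C^\infty$ extensions that solve the equations. Our data are very special. The theorem makes no claim about generic points of the threshold, or about analytic data.

To explain how the solution can be smooth, recall the self-similar case $f=-k\log|\tau|$. There $|r\partial_r\phi|=k$ along the past cone of the singularity, and the H\"older exponent of $\phi$ across that cone is $1/(1-k^2)$. This exponent becomes infinite as $k\to1$, but the naked singularities of \cite{Chr4} have $k^2<\frac13$. In our solution the mean of $(r\partial_r\phi)^2$ along the cone, with respect to $\log r$, tends to $1$. At the same time $r\partial_r\phi$ changes sign so often that $\phi$ hardly grows.

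The argument has two parts. First we solve \eqref{ESF} sideways, starting from the axis. We find a scale invariant flux which decreases outward, and weighted versions of it which control large solutions uniformly over infinitely many scales. Then we build the trace out of steeper and steeper linear ramps. Each ramp creates an approximate copy of Wyman's static solution \cite{Wy}. An averaging argument selects the moment at which to start the next ramp, so that almost no blueshift is lost. At a sparse set of scales we leave a long gap. These gaps make the estimates insensitive to what happens at smaller scales, and they leave room for the profiles in part d).

The principle of prescribing the concentration, integrating outward from $r=0$, and accepting the resulting radiation on the light cone, whose regularity is governed by the rate of concentration, is due to Krieger, Schlag and Tataru \cite{KST} in the setting of wave maps. The scale invariant unknowns and the role of the blueshift come from \cite{Chr2}, \cite{Chr5}. Monotone scale invariant quantities are familiar for expanding cosmologies \cite{FM}, \cite{Lo}, which the sideways problem resembles. Apart from standard local theory for hyperbolic systems, the only result which we use without proof is Christodoulou's trapped surface criterion, stated in Section~\ref{sec:proof}.

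\section{The sideways problem}\label{sec:side}

\subsection{The equations}
Away from the axis, \eqref{ESF} consists of the wave equations
\begin{equation}\label{wave}
\begin{gathered}
(r^2)_{uv}=-\tfrac12\Omega^2,\qquad (r\phi_v)_u=-r_v\phi_u,\\
(\log\Omega^2)_{uv}=\frac{\Omega^2+4r_ur_v}{2r^2}-2\phi_u\phi_v,
\end{gathered}
\end{equation}
together with the constraint $(\Omega^{-2}r_u)_u=-r\Omega^{-2}\phi_u^2$ and its analogue in $v$. The constraints are propagated by \eqref{wave}. For a regular solution we set
\[
\rho=\log r,\qquad w=\Big(1-\frac{2m}r\Big)^{-1},\qquad \kappa=w\rho_v,
\]
\[
D=\rho_v^{-1}\partial_v,\qquad \Db=\rho_u^{-1}\partial_u,\qquad \theta=D\phi,\qquad\zeta=\Db\phi .
\]
Thus $D$ and $\Db$ equal $r\partial_r$ along outgoing, respectively incoming, rays. The \emph{length} of a null segment will mean the variation of $\rho$ along it. The equations give
\begin{align}
\Db\theta&=-\zeta-(w-1)\theta,& \Db w&=w(\zeta^2+1-w),& \Db\log\rho_v&=w-2,\label{in}\\
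D\zeta&=-\theta-(w-1)\zeta,& Dw&=w(\theta^2+1-w),& D\log|\rho_u|&=w-2,\label{out}
\end{align}
and hence
\begin{equation}\label{kappa}
\Db\log\kappa=\zeta^2-1,\qquad \Db(\theta+\phi)=(w-1)\big(\phi-(\theta+\phi)\big).
\end{equation}
Every statement has a mirror image under the reflection $(u,v)\mapsto(-v,-u)$.

On the axis $m=0$ and $r_v=-r_u=\frac12$. Since $2m_v=\theta^2r_v/w$, we have $w\ge1$. Then $\Db\log r_v=w-1\ge0$, so that
\begin{equation}\label{rlow}
r_v\ge\tfrac12,\qquad r\ge\tfrac12(v-u).
\end{equation}
By \eqref{kappa}, $\theta+\phi$ is an average of the values of $\phi$ on the incoming segment between the given point and the axis. Therefore
\begin{equation}\label{max}
|\theta(u,v)|\le2\sup_{u\le u'\le v}|\phi(u',v)|,\qquad
|\zeta(u,v)|\le2\sup_{u\le v'\le v}|\phi(u,v')| .
\end{equation}

\subsection{The solution near the axis}
Fix constants $C_1,C_2,\dots$ We say that $f$ \emph{has scale $\ell$} on an interval if it agrees there with a function on $\R$ whose $j$-th derivative is bounded by $C_j\ell^{-j}$ for each $j\ge1$. The \emph{triangle over} $[a,b]$ is the set $\{a\le u\le v\le b\}$.

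\begin{lemma}\label{axis}
There is $c_0\in(0,\frac12]$ with the following property. If $f$ has scale $\ell$ on $[a,b]$ and $b-a\le c_0\ell$, then there is a unique regular solution with trace $f$ on the triangle over $[a,b]$. It satisfies
\[
\tfrac12\le r_v,|r_u|\le1,\qquad |\phi-f(a)|\le1,\qquad \theta^2+\zeta^2+(w-1)\lesssim (r/\ell)^2 .
\]
Here $c_0$ and the implicit constant depend only on $C_1,\dots,C_4$. In addition, each $D^j\phi$, $j\ge1$, is bounded in terms of the sequence $(C_i)$.
\end{lemma}

\begin{proof}
By scaling we may take $\ell=1$, and we cut off $f'$ at unit distance from $[a,b]$. We use polar coordinates,
\[
g=-wc^2d\tau^2+w\,dr^2+r^2d\sigma_{S^2},\qquad X=\phi_r,\quad \Pi=\phi_\tau/c,\quad w=1+r^2Z .
\]
The wave equation and the $\tau\tau$ and $rr$ components of the Einstein equations become
\begin{gather*}
\Pi_r=c^{-1}X_\tau-rZ\Pi,\qquad X_r+\frac2rX=c^{-1}\Pi_\tau-rZX,\qquad c_r=rZc,\\
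(r^3Z)_r=r^2\big[X^2+\Pi^2+r^2Z(X^2+\Pi^2-Z)\big],
\end{gather*}
with $(\Pi,X,c)=(f',0,1)$ at $r=0$. We regard $r$ as time, and write the last equation as $Z=\int_0^1y^2[\,\cdots](\tau,yr)\,dy$. The first two equations are symmetric hyperbolic. Their only singular term, $2X/r$, has a favorable sign in the energy estimate and commutes with $\partial_\tau$. The corresponding linear problem is therefore solved, with the usual $H^s(\R_\tau)$ bounds, by replacing $2/r$ with $2/(r+\eps)$ and letting $\eps\to0$. The equations for $c$ and $Z$ lose no derivatives. The standard iteration now gives a unique solution for $r\le r_0$, where $r_0$ depends only on $\|f'\|_{H^3}$, with persistence of higher regularity and with propagation inside the null cones.

The integral formula for $Z$ and the formula
\[
X=r\int_0^1y^2\,(c^{-1}\Pi_\tau-rZX)(\tau,yr)\,dy
\]
give smoothness in $r$ up to $r=0$, by induction. The Taylor coefficients at $r=0$ are determined recursively, and the system is invariant under $(r,X)\mapsto(-r,-X)$. Hence $X$ has an odd Taylor series and $\Pi,c,Z$ have even ones, which is smoothness at the axis in four dimensions.

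The remaining Einstein equation in the $(\tau,r)$ plane is $E:=m_\tau-r^2cX\Pi/w=0$. The system gives $E_r=-r(X^2+\Pi^2)E$, and $E=0$ at $r=0$, so $E$ vanishes. The angular equation follows from the Bianchi identity. Finally, we label null rays by the times at which they meet the axis. The bounds follow from $\theta=r(X+\Pi)$, $\zeta=r(X-\Pi)$, $D=r\partial_r+c^{-1}r\partial_\tau$ and $\Db\log r_v=D\log|r_u|=w-1$.
\end{proof}

\subsection{Monotonicity formulas}
Given a function $F(w,z)$ and a weight $W>0$, define $\calL_WF$ by
\[
\partial_v\big(WF(w,\zeta)|\rho_u|\big)-\partial_u\big(WF(w,\theta)\rho_v\big)=W\rho_v|\rho_u|\,\calL_WF .
\]
The associated \emph{flux} through a curve is
\[
\int W\big(F(w,\theta)\,\rho_v\,|dv|+F(w,\zeta)\,|\rho_u|\,|du|\big).
\]
Consider a region bounded by null segments and by segments on which $v-u$ is constant. The flux through its outer sides, those facing larger $r$, equals the flux through its inner sides plus $\iint W\rho_v|\rho_u|\calL_WF\,du\,dv$.

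For $W=1$ and $F=A(w)+B(w)z^2$, equations \eqref{in} and \eqref{out} give
\begin{equation}\label{LF}
\begin{split}
\calL_1F={}&2\big[(w-2)A-w(w-1)A'\big]+w\big[A'-B-(w-1)B'\big](\theta^2+\zeta^2)\\
&-4B\theta\zeta+2wB'\theta^2\zeta^2 .
\end{split}
\end{equation}

\begin{lemma}\label{ent1}
The function $F_1=w-1-2\log(w/2)+z^2$ satisfies $F_1\ge1+z^2$, $F_1\asymp w+z^2$, and
\begin{equation}\label{LF1}
\calL_1F_1=-2(\theta+\zeta)^2-4(w-2)\log(w/2)\le0 .
\end{equation}
Moreover, for any rectangle $[u_1,u_2]\times[v_1,v_2]$ with $u_2<v_1$,
\begin{equation}\label{rect}
\log\frac{\kappa(u_1,v_2)}{\kappa(u_2,v_2)}\le\int_{v=v_1}\big(F_1(w,\zeta)-2\big)|d\rho|+3\int_{u=u_2}F_1(w,\theta)\,d\rho,
\end{equation}
where the integrals are taken over sides of the rectangle.
\end{lemma}

\begin{proof}
The function $w-1-2\log(w/2)$ has its minimum $1$ at $w=2$, and \eqref{LF1} follows from \eqref{LF}. The inner sides of the rectangle are $v=v_1$ and $u=u_2$. The lengths of the sides $v=v_2$ and $u=u_2$ have the same sum as those of the sides $v=v_1$ and $u=u_1$. Subtracting twice this relation from the flux inequality, we obtain
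\[
\int_{v=v_2}(F_1-2)|d\rho|+\int_{u=u_1}(F_1+2)\,d\rho\le\int_{v=v_1}(F_1-2)|d\rho|+\int_{u=u_2}(F_1+2)\,d\rho .
\]
Since $F_1(w,\zeta)-2\ge\zeta^2-1$, the first term dominates the left side of \eqref{rect}, by \eqref{kappa}.
\end{proof}

The right side of \eqref{LF1} vanishes when $w=2$ and $\theta=-\zeta$. With a weight which depends on $\phi$ the inequality can be made strict.

\begin{lemma}\label{ent2}
There are absolute constants $\beta_0,c_1>0$ such that for $|\beta|\le\beta_0$ there is a function $F^\beta\asymp w+z^2$ with
\[
\calL_WF^\beta\le-c_1\beta^2w,\qquad\text{where}\quad W=r^\delta e^{\beta\phi},\quad\delta=c_1\beta^2 .
\]
\end{lemma}

\begin{proof}
Put
\[
s=\theta+\zeta,\qquad p=w-2,\qquad q=1+\theta\zeta,\qquad E=ws^2+\frac{p^2+q^2}w .
\]
Then $q\le1+s^2/4$ and $w+|q|\lesssim1+E$. From \eqref{LF} we compute
\begin{gather*}
\calL_1(1+z^2)=-ws^2+2pq,\\
\calL_1\Big(w-1+z^2+\frac{2(1+z^2)}w\Big)=-\frac4w\,(s^2+p^2+pq+q^2)\le-\frac2w\,(p^2+q^2).
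\end{gather*}
We claim that
\begin{equation}\label{pq}
2pq\le\tfrac12ws^2+\frac4w(p^2+q^2),\qquad q\le\tfrac12+2E .
\end{equation}
For $w\le4$ this follows from $2pq\le p^2+q^2$ and $2q\le1+q^2$. For $w\ge4$ it follows from $q\le1+s^2/4$, $2p\le4p^2/w$ and $p^2/w\ge1$.

Adding the first function to three times the second gives $F=A+Bz^2$, where $A=3w-2+6/w$ and $B=4+6/w$. By \eqref{pq} we have $\calL_1F\le-E/2$. Note that $A-B=3p$. Let $\gamma=\beta/32$ and $F^\beta=F+\gamma z$. Since $\calL_1z=-2s$,
\begin{align*}
\calL_WF^\beta&=\calL_1F-2\gamma s+(\delta+\beta\zeta)F^\beta(w,\theta)+(\delta+\beta\theta)F^\beta(w,\zeta)\\
&=\calL_1F-2\gamma s+\beta(3p+Bq)s+2\beta\gamma(q-1)+\delta\big[2A+B(\theta^2+\zeta^2)+\gamma s\big].
\end{align*}
Here $2|\gamma s|\le E/8+\beta\gamma/4$ and $|(3p+Bq)s|\lesssim E$. By \eqref{pq}, $2\beta\gamma(q-1)\le-\beta\gamma+4\beta\gamma E$. The last bracket is $O(1+E)$. Therefore
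\[
\calL_WF^\beta\le-\big(\tfrac38-C|\beta|-C\delta\big)E-\tfrac34\beta\gamma+C\delta .
\]
For small $\beta_0$ and $c_1$ this is at most $-E/4-\beta^2/64\le-c_1\beta^2w$.
\end{proof}

\begin{proposition}\label{global}
Every $f\in C^\infty(J)$ is the trace of a unique regular solution $S[f]$. Its restriction to the triangle over $[a,b]$ depends only on $f|_{[a,b]}$. The map $f\mapsto S[f]$ is continuous for smooth convergence on compact sets.
\end{proposition}

\begin{proof}
We may assume that $J$ is compact. Lemma~\ref{axis}, with suitable $C_j$, gives the solution for $v-u\le d_0$, for some $d_0>0$. We continue it by means of \eqref{wave}, with $v-u$ as time. Consider the two null segments which join any further point to the line $v-u=d_0$. By \eqref{LF1}, the flux of $F_1$ through them is at most the total flux through this line. This bounds $\rho$ and $\phi$. Then \eqref{max} bounds $\theta$ and $\zeta$, and \eqref{in}, \eqref{out} bound $w$, $\log\rho_v$ and $\log|\rho_u|$. So the signs of $r_u,r_v$ persist, and $\log r$, $\log\Omega$ and the first derivatives of $r$ and $\phi$ stay bounded. This is the continuation criterion for the semilinear system \eqref{wave}. All bounds are uniform for $f$ in a bounded subset of $C^\infty(J)$, so continuity follows from compactness and uniqueness.
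\end{proof}

\section{Traces with many scales}\label{sec:scales}

Let $n_0$ be a large perfect square. For $n\ge n_0$ we set
\begin{equation}\label{param}
h_n=\log\log n,\qquad \ell_n=e^{-L_n}\ell_{n-1},\qquad
L_n=\begin{cases}n^{1/4}&\text{if $n$ is a square,}\\ h_n&\text{otherwise,}\end{cases}
\end{equation}
with $\ell_{n_0-1}\asymp1$. We write $\omega_n$ for any quantity of the form $e^{Ch_n}=(\log n)^C$. Up to and including Lemma~\ref{growth}, all constants are independent of $n$ and $n_0$, and $n_0$ is taken large in terms of them.

\begin{defi}\label{adm}
A smooth function $f$ on an interval is \emph{admissible} if there are closed intervals $I_{n_0}\supset I_{n_0+1}\supset\cdots$, empty from some index on, such that $|I_n|\lesssim h_n\ell_n$, $f=0$ outside $I_{n_0}$, and on each component of the complement of $I_{n+1}$ the function $f$ has scale $\ell_n$ and satisfies $|f|\lesssim h_n$.
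\end{defi}

The point of the next estimate is that it does not depend on the number of scales which are present.

\begin{proposition}\label{apriori}
Let $f$ be admissible and $n\ge n_0$. In the region $r\ge c_0\ell_n/2$ the solution $S[f]$ satisfies
\begin{equation}\label{ap1}
|\phi|\lesssim h_n,\qquad r\le\omega_n\,(v-u+\ell_n).
\end{equation}
On outgoing, respectively incoming, segments of length at most $1$ in this region,
\begin{equation}\label{ap2}
\int(w+\theta^2)\,d\rho\le\omega_n,\qquad\int(w+\zeta^2)\,|d\rho|\le\omega_n .
\end{equation}
\end{proposition}

\begin{proof}
Fix a point $(u,v)$ in the region. Divide $[u,v]$ into finitely many intervals $J_i$ such that $f$ has scale $|J_i|/c_0$ on $J_i$. Remove the triangles over the $J_i$ from the triangle over $[u,v]$, and apply Lemma~\ref{ent2} with $\beta=\pm\beta_0$ in what remains. This set touches the axis at finitely many points. Cutting them off along $v-u=\eps$ produces a flux $O(\eps^\delta)$, which disappears as $\eps\to0$. By Lemma~\ref{axis}, the flux through the sides of the small triangles is at most a constant times
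\[
\Sigma=\sum_i|J_i|^\delta\exp\big(\beta_0\sup_{J_i}|f|\big).
\]
Hence on the outgoing side of the large triangle
\begin{equation}\label{wflux}
\int r^\delta e^{\beta_0|\phi|}(w+\theta^2)\,d\rho\lesssim\Sigma,
\end{equation}
and the same holds with $\zeta$ on the incoming side. The integrand controls $D(r^\delta e^{\pm\beta_0\phi})$, so that $r^\delta e^{\beta_0|\phi|}\lesssim\Sigma$ at $(u,v)$.

It remains to choose the intervals. Let $d=v-u$. Let $j$ be the smallest index in $[n_0,n]$ with $\ell_j\le d$, and let $j=n$ if there is none. Outside $I_j$ either $f=0$, or $f$ has scale $\ell_{j-1}>d$, so $O(1)$ intervals suffice there. For $i\ge j$, the set $I_i\setminus I_{i+1}$ requires $O(h_i)$ intervals of size at most $c_0\ell_i$. The numbers $e^{Ch_i}\ell_i^\delta$ decrease at least by a factor $2$ at each step. Therefore
\[
\Sigma\lesssim e^{Ch_j}d^\delta+\sum_{i\ge j}e^{Ch_i}\ell_i^\delta\le\omega_n(d+\ell_n)^\delta .
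\]
Since $d+\ell_n\lesssim r$ by \eqref{rlow}, we obtain \eqref{ap1}. For \eqref{ap2} we use \eqref{wflux}, with $(u,v)$ the outer endpoint of the segment.
\end{proof}

\section{The construction of the trace}\label{sec:trace}

\subsection{The building blocks}
Fix a smooth ramp $\chi$ with $\chi=0$ on $(-\infty,0]$, $0\le\chi'\le1$, and $\chi'=1$ on $[1,\infty)$. The trace will be the limit of the sums
\begin{equation}\label{sum}
f^{(n)}(\tau)=\sum_{j=n_0}^ng_j\Big(\frac{\tau-\tau_j}{\ell_j}\Big),\qquad 0\le\tau_{j+1}-\tau_j\le b_0h_j\ell_j,
\end{equation}
where $\tau_{n_0}$ is arbitrary and $b_0\ge1$ is an absolute constant chosen below.

If $n$ is not a square, we let $g_n=\chi$ when $f^{(n-1)}(\tau_n)\le0$, and $g_n=-\chi$ otherwise. The time $\tau_{n+1}$ will be given by Proposition~\ref{ramp}.

If $n$ is a square, we set $\tau_{n+1}=\tau_n+h_n\ell_n$ and define $g_n$ as follows. Take a sequence $G_i\in C_0^\infty((-\infty,0))$ which is dense in $C^\infty((-\infty,0))$. Choose $A_i\ge1$ so that the derivatives of $G_i(\cdot/A_i)$ of orders $1,\dots,i+4$ are bounded by $1$. Then choose increasing squares $\nu_i>n_0$ so large that
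\[
A_i+\sup|G_i|\le h_{\nu_i},\qquad {\rm supp}\,G_i(\cdot/A_i)\subset(-h_{\nu_i},0).
\]
We put $g_{\nu_i}(s)=G_i((s-h_{\nu_i})/A_i)$, and $g_n=0$ for all other squares. So for a square $n$, the $n$-th term of \eqref{sum} is supported in $(\tau_n,\tau_{n+1})$ and is bounded by $h_n$.

For each $j\ge1$ the derivatives $g_n^{(j)}$ are bounded uniformly in $n$. The bounds for $j\le4$ are absolute, and $|g_n'|\le1$. We can therefore fix the constants $C_j$, with $C_1,\dots,C_4$ absolute, so that $f^{(n)}$ has scale $\ell_n$ on $\R$, whatever the times $\tau_j$. We take them large enough to serve also for the truncations \eqref{fN} below. This fixes $c_0$.

\begin{lemma}\label{ampl}
The function $f^{(n)}$ is admissible on $(-\infty,b]$, where $b=\tau_n+b_0h_n\ell_n$, with $I_j=[\tau_j,b]$ for $j\le n$ and $I_j=\emptyset$ for $j>n$.
\end{lemma}

\begin{proof}
It is enough to show, for each $n$, that $|f^{(n)}|\lesssim h_n$ on $[\tau_n,b]$. At any time at most one term with a square index is nonzero. Let $j\le n$ be the last non-square index with $g_j=\chi$. Then $f^{(n)}(\tau_j)\le0$ and all later ramps are nonpositive. Hence for $\tau\in[\tau_n,b]$
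\[
f^{(n)}(\tau)\le\sum_{i\le j}\frac{\tau-\tau_j}{\ell_i}+h_n\lesssim h_n .
\]
If there is no such $j$, then $f^{(n)}\le h_n$. The lower bound is proved in the same way.
\end{proof}

\subsection{Measuring the blueshift}
Let $u_n=\tau_n-c_0\ell_{n-1}$ and $u_*=u_{n_0}$. We define
\begin{equation}\label{KL}
\begin{gathered}
K(u,v)=\frac{\kappa(u,v)}{\kappa(u_*,v)}=\exp\int_{u_*}^u(1-\zeta^2)|\rho_u|\,du',\\
\Lambda(u,v)=1+\int_{u_*}^uK|\rho_u|\,du' .
\end{gathered}
\end{equation}
In flat space $K$ grows like $1/r$ toward the axis. Our goal is $K=r^{o(1)}$. We will follow the numbers
\[
K_n=K(u_n,\tau_n),\qquad\Lambda_n=\Lambda(u_n,\tau_n),\qquad P_n=\Lambda_n/K_n .
\]
They depend only on the trace before time $\tau_n$, and they equal $1$ for $n=n_0$.

\begin{lemma}\label{compare}
Suppose that $|\zeta|\le H$, where $H\ge1$, on a rectangle $[u_*,\bar u]\times[v_0,v_1]$ with $\bar u<v_0$. Then $K(u,v)\lesssim H^2\Lambda(\bar u,v)$ there, and for $u_*\le u\le\bar u$
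\begin{equation}\label{comp}
\begin{split}
\Big|\log\frac{K(u,v_1)}{K(u,v_0)}\Big|&+\Big|\log\frac{\rho_u(u,v_1)}{\rho_u(u,v_0)}\Big|\\
&\lesssim H^2\iint(\kappa+|\phi_v|)|\rho_u|\,du'\,dv+\int_{v_0}^{v_1}\kappa(u,v)\,dv,
\end{split}
\end{equation}
where the double integral is over the rectangle.
\end{lemma}

\begin{proof}
The first claim follows from $|K_u|\le H^2K|\rho_u|$. For the second, \eqref{out} gives
\[
\partial_v\big[(1-\zeta^2)|\rho_u|\big]=\big(2\zeta\phi_v+\kappa\zeta^2+\kappa-2\rho_v\big)|\rho_u|,\qquad
\partial_v\log|\rho_u|=\kappa-2\rho_v,
\]
and $0<\rho_v\le\kappa$.
\end{proof}

\subsection{The choice of the switching times}
Passing from the scale $\ell_{n-1}$ to the scale $\ell_n$ through flat space multiplies $K$ by $e^{h_n}$. The next result shows that a ramp reduces the cost to a power of $h_n$.

\begin{proposition}\label{ramp}
There are absolute constants $b_0,C_*$ such that for each non-square $n$ one can choose $\tau_{n+1}\in[\tau_n,\tau_n+b_0h_n\ell_n]$ with
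\begin{equation}\label{rampest}
\Lambda_{n+1}\le h_n^8\Lambda_n,\qquad P_{n+1}\le\max\big\{P_n/2,\ \exp(C_*h_n^3)\big\}.
\end{equation}
\end{proposition}

\begin{proof}
We write $h=h_n$ and $b=\tau_n+b_0h\ell_n$, and work with $S[f^{(n)}]$ in the region $v\le b$.

\medskip
{\bf Step 1:} {\em If $b_0$ is large, then $r(\tau_n,b)\ge e^{2h}\ell_n$.}

\smallskip\noindent
In this step the constants do not depend on $b_0$. With $d=b_0h$ we have
\[
|f^{(n)}(b)-f^{(n)}(\tau_n)|\ge d-1-2de^{-h}\ge d/2 .
\]
Consider the segment $v-u=c_0\ell_n$ in the triangle over $[\tau_n,b]$. By Lemma~\ref{axis}, the flux of $F_1$ through it is at most $Cd$. The values of $\phi$ at its endpoints differ by at most $2$ from $f^{(n)}(\tau_n)$ and $f^{(n)}(b)$. The null segments from these endpoints to $(\tau_n,b)$ have length at most $y=\log(2r(\tau_n,b)/c_0\ell_n)$. By \eqref{LF1}, the integrals of $\theta^2$, respectively $\zeta^2$, along them are at most $Cd$. The Cauchy-Schwarz inequality gives $d/2\le4+C\sqrt{dy}$, so $y\ge d/C$. We fix $b_0$ so that the claim holds.

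\medskip
{\bf Step 2:} {\em The region $u\le u_n$ hardly changes during a short time.}

\smallskip\noindent
By Lemmas~\ref{axis} and \ref{ampl} and by \eqref{ap1}, we have $|\phi|\lesssim h$ everywhere. So $|\theta|+|\zeta|\lesssim h$ by \eqref{max}. Introduce the time of a distant observer,
\begin{equation}\label{clock}
t(v)=\int_{\tau_n}^v\kappa(u_*,v')\,dv',\qquad\text{so that}\quad\kappa\,dv=K\,dt .
\end{equation}
Let $v_1$ be the largest $v\le b$ with $t(v)\le h^{-4}\Lambda_n^{-1}$. We claim that
\begin{equation}\label{boot}
\frac12\le\frac{K(u,v)}{K(u,\tau_n)}\le2,\qquad\frac12\le\frac{\rho_u(u,v)}{\rho_u(u,\tau_n)}\le2\qquad\text{for }u_*\le u\le u_n
\end{equation}
and $\tau_n\le v\le v_1$. As long as \eqref{boot} holds, we have on $[u_*,u_n]\times[\tau_n,v]$
\[
\iint(\kappa+|\phi_v|)|\rho_u|\lesssim h\Lambda_nt(v)\le h^{-3},\qquad
\int\kappa\,dv\lesssim h^2\Lambda_nt(v)\le h^{-2}.
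\]
So the right side of \eqref{comp} is $O(1/h)$, and the claim follows by continuity. In particular, for $\tau_n\le v\le v_1$,
\begin{equation}\label{outer}
\Lambda(u_n,v)\le4\Lambda_n,\qquad r(u_n,v)\le2r(u_n,\tau_n)\le\ell_{n-1}.
\end{equation}
On the other hand, $r(u_n,b)\ge r(\tau_n,b)\ge e^h\ell_{n-1}$ by Step 1. Hence $v_1<b$, which means that $t(v_1)=h^{-4}\Lambda_n^{-1}$.

\medskip
{\bf Step 3:} {\em Averaging over the incoming rays.}

\smallskip\noindent
We apply Lemma~\ref{ent2} with $\beta=1/h$ in the region
\[
\mathcal G=\{\tau_n\le v\le v_1,\ u_n\le u\le v-c_0\ell_n\}.
\]
There $c_0\ell_n/2\le r\le\ell_{n-1}$, so $(r/\ell_n)^\delta e^{\beta\phi}\asymp1$. The inner sides of $\mathcal G$ lie on $v=\tau_n$ and on $v-u=c_0\ell_n$. Lemma~\ref{axis} applies to them with the scales $\ell_{n-1}$ and $\ell_n$ respectively, and shows that the flux through them, with this normalized weight, is $O(h)$. Consequently
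\[
\int_{\tau_n}^{v_1}\big[\Lambda(v-c_0\ell_n,v)-\Lambda(u_n,v)\big]\,dt(v)=\iint_{\mathcal G}w\rho_v|\rho_u|\,du\,dv\lesssim h^3 .
\]
By Step 2, the continuous function $v\mapsto\Lambda(v-c_0\ell_n,v)$ takes a value $O(h^7\Lambda_n)$ somewhere on $[\tau_n,v_1]$. Let $\tau_{n+1}$ be the first point of this interval at which it is at most $h^8\Lambda_n$. This gives the first inequality in \eqref{rampest}.

If $\tau_{n+1}=\tau_n$, then $|\zeta|\lesssim r/\ell_{n-1}$ on this ray between $u_n$ and $u_{n+1}$. So $K_{n+1}\gtrsim e^hK_n$, and $P_{n+1}\le Ch^8e^{-h}P_n\le P_n/2$.

If $\tau_{n+1}>\tau_n$, then $\Lambda_{n+1}=h^8\Lambda_n$. By \eqref{outer}, at least half of $\Lambda_{n+1}$ comes from the segment $u_n\le u\le u_{n+1}$ of the ray $v=\tau_{n+1}$. This segment has length $O(h)$ and $|\zeta|\lesssim h$ on it, so $\log K$ varies by $O(h^3)$ along it. Thus $\Lambda_{n+1}\le\exp(C_*h^3)K_{n+1}$.
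\end{proof}

This completes the definition of the times $\tau_n$. They converge, and $\lim\tau_n-\tau_{n_0}\lesssim h_{n_0}\ell_{n_0}\ll c_0\ell_{n_0-1}$. After a translation and a dilation by a factor comparable to $1$, we may assume that
\[
\lim\tau_n=0,\qquad u_*=-1,\qquad\tau_{n_0}>-\tfrac12 .
\]
Let $f=\lim f^{(n)}$ on $(-\infty,0)$, and extend it evenly to $\R\setminus\{0\}$. For a square $N>n_0$, let $f_N$ be the even function which vanishes near $-\infty$ and satisfies
\begin{equation}\label{fN}
f_N'(\tau)=\Big[1-\chi'\Big(\frac{\tau-\tau_N}{\ell_N}\Big)\Big]\frac{d}{d\tau}f^{(N-1)}(\tau),\qquad\tau\le0 .
\end{equation}
Since $\tau_N+h_N\ell_N\le0$, it is constant near $0$, and hence smooth. It equals $f$ for $|\tau|\ge|\tau_N|$. It is admissible on $\R$, uniformly in $N$, with $I_n=[\tau_n,-\tau_n]$ for $n\le N$ and $I_n=\emptyset$ for $n>N$. In the next two sections we estimate $S[f_N]$, and all bounds are uniform in $N$.

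\section{The blueshift estimate}\label{sec:blue}

So far we have information only on the rays $v=\tau_n$. We now use the gaps at the square indices to extend it to all rays, including those which reach the axis after the singular time. Note first that
\begin{equation}\label{zeta}
|\zeta(u,v)|\lesssim h_n\qquad\text{for }u\le u_n,\ n\le N .
\end{equation}
Indeed, $|\phi|\lesssim h_n$ on such an outgoing ray, by Lemma~\ref{axis} for $v-u\le c_0\ell_{n-1}$ and by \eqref{ap1} afterwards. So \eqref{max} applies.

\begin{lemma}\label{gap}
Let $n\le N$ be a square with $P_n\le\exp(C_*h_n^3)$. Then \eqref{boot} holds for all $v\in I_n$, and
\begin{equation}\label{thin}
\int_{I_n}\kappa(u,v)\,dv\le e^{-L_n/4},\qquad-1\le u\le u_n .
\end{equation}
In particular, $r(u_n,v)\asymp\ell_{n-1}$ for $v\in I_n$.
\end{lemma}

\begin{proof}
Let $u'=\tau_n-c_0\ell_n$. On the segment $\{u'\}\times I_n$ we have $c_0\ell_n/2\le r\le\omega_n\ell_n$ by \eqref{ap1}. So the flux of $F_1$ through it is at most $\omega_n$, by \eqref{ap2}. The segment $[u_n,u']\times\{\tau_n\}$ has length $L_n+O(1)$, and on it $F_1=2\log2+O(r^2/\ell_{n-1}^2)$ by Lemma~\ref{axis}. Since $2-2\log2>\frac12$, inequality \eqref{rect} gives
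\[
\kappa(u_n,v)\le e^{-L_n/2+\omega_n}\kappa(u',v),\qquad v\in I_n .
\]
As $L_n=n^{1/4}$ is much larger than any power of $\log n$, it follows that
\[
\int_{I_n}\kappa(u_n,v)\,dv\le e^{-L_n/3}.
\]

Now suppose that \eqref{boot} holds on $[\tau_n,v]\subset I_n$. With $t$ as in \eqref{clock}, we have $K_nt(v)\le2e^{-L_n/3}$. By \eqref{zeta} and Lemma~\ref{compare}, for $-1\le u\le u_n$,
\[
\int_{\tau_n}^v\kappa\,dv'\le Ch_n^2\Lambda_nt(v)\le Ch_n^2P_ne^{-L_n/3}\le e^{-L_n/4}.
\]
Then $\int_{\tau_n}^v|\phi_v|\,dv'\le\omega_ne^{-L_n/8}$, by \eqref{ap2} and the Cauchy-Schwarz inequality. The segment $[-1,u_n]\times\{\tau_n\}$ has length at most $n^2$, by \eqref{param} and \eqref{ap1}. Hence the right side of \eqref{comp} is at most $n^2\omega_ne^{-L_n/8}\ll1$. By continuity, \eqref{boot} holds on all of $I_n$, and so does \eqref{thin}.
\end{proof}

\begin{lemma}\label{growth}
For every square $n\ge n_0$ we have $P_n\le\exp(C_*h_n^3)$. If also $n\le N$, then
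\begin{equation}\label{marked}
|\log K(u_n,v)|\lesssim n\log h_n,\qquad v\in I_n .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the bound on $P_n$ holds for a square $n$, as it does for $n_0$. We apply Lemma~\ref{gap}, with any $N>n$, to the ray $v=\tau_{n+1}$. It gives $\Lambda(u_n,\tau_{n+1})\le4\Lambda_n$ and $K(u_n,\tau_{n+1})\asymp K_n$. The part of this ray between $u_n$ and $u_{n+1}$ has length $O(L_n)$, and $|\zeta|\lesssim h_n$ on it by \eqref{zeta}. Therefore
\[
\Lambda_{n+1}\le e^{Ch_n^2n^{1/4}}\Lambda_n,\qquad P_{n+1}\le e^{Ch_n^2n^{1/4}}P_n .
\]
There are $2\sqrt n$ non-squares between $n$ and the next square $n'$. So \eqref{rampest} gives
\[
P_{n'}\le\max\big\{2^{-2\sqrt n}P_{n+1},\ \exp(C_*h_{n'}^3)\big\}=\exp(C_*h_{n'}^3).
\]
This closes the induction. Adding up the increments of $\log\Lambda_j$, we find
\[
0\le\log\Lambda_n\lesssim n\log h_n+n^{3/4}h_n^2\lesssim n\log h_n .
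\]
Since $\Lambda_n/P_n=K_n\lesssim h_n^2\Lambda_n$, the bound \eqref{marked} follows from \eqref{boot}.
\end{proof}

From now on $n_0$ is fixed, and constants may depend on it. For $v\in\R$ let $n(v)$ be the smallest square $n>n_0$ with $v\notin I_n$, and put
\[
u^0(v)=v-c_0\ell_{n(v)} .
\]
With $n=n(v)$, the interval $I_{n+1}$ is either empty or at distance at least $h_n\ell_n$ from $v$. Thus $f_N$ has scale $\ell_n$ on $[u^0(v),v]$, and Lemma~\ref{axis} describes the incoming ray between the axis and $u^0(v)$. The rest of the ray is covered by the following result.

\begin{proposition}\label{blue}
Let $R\ge1$ and $\eta>0$. For $-\frac12\le v\le R$ and $-R\le u\le u^0(v)$ we have
\[
K+K^{-1}+w+\int(1+\zeta^2)\,|d\rho|\le C_{R,\eta}\,r^{-\eta}.
\]
The integral is over the incoming segment of length $1$ with outer endpoint $(u,v)$.
\end{proposition}

\begin{proof}
By \eqref{ap1}, $r\le C_R$. Let $i\ge n_0$ be the smallest index with $\ell_i\le r$. Then $\omega_i=o(\log(1/r))$ as $r\to0$. By \eqref{ap2}, the integral of $w+\zeta^2$ over the segment is at most $\omega_i$. So $w\le\omega_i$ at some point of the segment, and $\Db\log w\le\zeta^2$ gives $\log w\le\omega_i$ at $(u,v)$. This takes care of the last two terms.

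If $r$ is bounded from below, then $\log K$ is bounded, by \eqref{KL} and \eqref{ap2}. Suppose that $r$ is small. Then $u>-1$, the index $n(v)$ is large, and $v\in I_j$ for all squares $j<n(v)$. Let $j$ be the largest of these squares with $u_j\le u$, and let $j'$ be the next square. Either $j'=n(v)$ or $u<u_{j'}$, and in both cases
\[
c_0\ell_{j'}/2\le r(u,v)\le r(u_j,v)\lesssim\ell_{j-1}.
\]
In particular $j\to\infty$ as $r\to0$. The segment between $u_j$ and $u$ has length $O(\sqrt j\,h_j)$. By \eqref{marked} and \eqref{ap2},
\[
|\log K(u,v)|\lesssim j\log h_j+\sqrt j\,\omega_j .
\]
On the other hand, $\log(1/r)\gtrsim jh_j$ for large $j$. Hence $\log K=o(\log(1/r))$.
\end{proof}

\section{The transport equations}\label{sec:transport}

Here we convert the blueshift estimate into regularity. We introduce new null coordinates by
\[
V=V_N(v)=\begin{cases}2r(-1,v)-1,&v\ge-1,\\ v,&v\le-1,\end{cases}\qquad U=U_N(u)=-V_N(-u).
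\]
The solution is flat for $v\le-\frac12$, so $V=v$ there. For $v\ge-\frac12$ we have
\begin{equation}\label{rhoV}
\rho_V=\frac Kw\cdot\frac{w(-1,v)}{2r(-1,v)},\qquad\text{and so}\qquad\rho_V+\rho_V^{-1}\le C_{R,\eta}\,r^{-\eta}
\end{equation}
in the region of Proposition~\ref{blue}.

\begin{proposition}\label{reg}
Let $\theta_j=D^j\theta$ and $\zeta_j=\Db^j\zeta$. For $|u|,|v|\le R$, $j\ge0$ and $\eta>0$,
\begin{equation}\label{thetaj}
w+|\theta_j|+|\zeta_j|\le C_{R,j,\eta}\,r^{-\eta}.
\end{equation}
If in addition $v-u\ge1/R$, then $\rho$, $\phi$, $\log w$, $\log\rho_V$ and $\log|\rho_U|$ are bounded, together with all their derivatives in $U$ and $V$.
\end{proposition}

\begin{proof}
From \eqref{in} and \eqref{out} we obtain the commutation relation
\begin{equation}\label{comm}
\Db D=D\Db+(w-2)(\Db-D).
\end{equation}
It follows by induction that
\begin{equation}\label{hier}
\Db\theta_j=-\big[1+(j+1)(w-2)\big]\theta_j+\Phi_j,
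\end{equation}
where $\Phi_0=-\zeta$ and
\[
\Phi_{j+1}=D\Phi_j-(j+1)\theta_jDw+(w-2)\Db\theta_j .
\]
By \eqref{out}, $\Phi_j$ is a polynomial in $w,\zeta,\theta_0,\dots,\theta_{j-1}$ of degree at most one in $\zeta$. We rewrite \eqref{hier} as
\[
\Db\big(r\rho_V^{j+1}\theta_j\big)=r\rho_V^{j+1}\Phi_j .
\]

For $v\le-\frac12$, and for $u\ge u^0(v)$, the functions $w$ and $\theta_j$ are bounded by Lemma~\ref{axis}. Elsewhere we integrate outward from $u^0(v)$, assuming \eqref{thetaj} for $\theta_0,\dots,\theta_{j-1}$. By Proposition~\ref{blue} and \eqref{rhoV}, a segment of length $1$ at radius $r'$ contributes $O((r')^{1-\eta})$, for any $\eta>0$. The initial value obeys the same bound. These contributions form a geometric series, so $r\rho_V^{j+1}|\theta_j|\lesssim r^{1-\eta}$. Using \eqref{rhoV} once more, and since $\eta$ is arbitrary, we get \eqref{thetaj} for $\theta_j$. The bound for $\zeta_j$ follows by reflection, because $f_N$ is even.

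Now let $v-u\ge1/R$, so that $r$ is bounded from above and from below. By \eqref{in}, \eqref{out}, \eqref{hier} and its mirror image, the polynomials in $w$, $\theta_j$, $\zeta_j$ form an algebra which is closed under $D$ and $\Db$. So all derivatives of $\rho$, $\phi$ and $w$ with respect to these vector fields are bounded.

Next, \eqref{comm} shows that for any function $\Psi$
\begin{equation}\label{lin}
\Db D^j\Psi=\sum_{i=1}^ja_{ji}\,D^i\Psi+\sum_{i=0}^jb_{ji}\,D^i\Db\Psi,
\end{equation}
with coefficients which are polynomials in $w$ and the $\theta_i$. Take $\Psi=\log\rho_V$. Then $\Db\Psi=w-2$, and $\Psi=-\rho-\log2$ on $u=-1$. For $v\ge-\frac12$ we integrate \eqref{lin} from $u=-1$, over a segment of bounded length. This bounds all $D^j\Psi$, and then all mixed derivatives by \eqref{comm}. For $v\le-\frac12$ there is nothing to prove. By reflection the same holds for $\log|\rho_U|$. Since $\partial_V=\rho_VD$ and $\partial_U=\rho_U\Db$, the proof is complete.
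\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We shall use the following criterion. It is proved in \cite{Chr2}, and is restated in essentially this form in the introduction of \cite{Chr5}.

\begin{theorem}[Christodoulou]\label{trap}
There are constants $c,C>0$ with the following property. Consider an outgoing cone, with regular vertex, along which $r$ increases. Suppose that two of its spheres, with radii $r_1<r_2$ and masses $m_1,m_2$, satisfy
\[
\delta_0:=\frac{r_2}{r_1}-1\le c,\qquad\frac{2(m_2-m_1)}{r_2}>C\delta_0\log\frac1{\delta_0}.
\]
Then the future development of the cone contains trapped spheres.
\end{theorem}

{\bf Step 1:} {\em The limit $N\to\infty$.}

\smallskip\noindent
The functions $V_N$ are locally bounded, and $V_N'\ge1$ by \eqref{rlow}. Let $v$ range over a compact subset of $\R\setminus\{0\}$ and fix a small $c>0$. Near the points $(v-c,v)$ the solution $S[f_N]$ equals $S[f]$ for large $N$. Evaluating $V_N'=\rho_v/\rho_V$ there, and using Proposition~\ref{reg}, we see that $V_N$ is bounded in $C^\infty_{\rm loc}(\R\setminus\{0\})$. By \eqref{thin} with $u=-1$, we have $|V_N(I_n)|\lesssim e^{-L_n/4}$ for squares $n\le N$. So the $V_N$ are also equicontinuous at $0$. A subsequence converges locally uniformly to a homeomorphism $V$ of $\R$, which is smooth with $V'\ge1$ away from $0$. Correspondingly $U_N\to U$.

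By Proposition~\ref{reg}, a further subsequence of the solutions converges smoothly, in the coordinates $(U,V)$, on compact subsets of the image of $\{u<v\}$. In these coordinates $\Omega^2=4wr^2\rho_V|\rho_U|$ is bounded from above and from below on such sets. So the limit is a smooth solution, with $r_U<0<r_V$. It agrees with $S[f]$ in the regions $\{v<0\}$ and $\{u>0\}$, which contain the whole axis except for $O$. The changes of coordinates on the overlaps are smooth. These three charts define $(\calM,g,\phi)$. The solution has no trapped spheres. It is Minkowskian for $v\le-\frac12$ and for $u\ge\frac12$, and so is each $S[f_N]$.

\medskip
{\bf Step 2:} {\em The blow-up limits.}

\smallskip\noindent
Let $n=\nu_i$ and $\lambda_i=A_i\ell_n$. For $\lambda_i\tau\le\tau_{n+1}$ we have
\[
f(\lambda_i\tau)=f^{(n-1)}(\lambda_i\tau)+G_i(\tau-\tau_{n+1}/\lambda_i).
\]
Here $|\tau_{n+1}|/\lambda_i\lesssim h_{n+1}e^{-h_{n+1}}\to0$. For $j\ge1$, the $j$-th derivative of the first term is at most $C_j(h_n\ell_n/\ell_{n-1})^j$, which also tends to zero. Given $G$, choose a subsequence along which $G_i\to G$, and put $c_i=f^{(n-1)}(0)$. Then $f(\lambda_i\,\cdot)-c_i\to G$ in $C^\infty((-\infty,0))$. This is the trace of the rescaled solution, so part d) follows from Proposition~\ref{global}.

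On the axis ${\rm Scal}=-2(f')^2$. Taking $G(\tau)=A\tau$, we get $\limsup_{\tau\uparrow0}\tau^2|{\rm Scal}|\ge2A^2$ for every $A$. This completes part a).

\medskip
{\bf Step 3:} {\em Asymptotic flatness.}

\smallskip\noindent
Consider $S[f_N]$ in the strip $-1\le u\le\frac12$, $v\ge1$. There $\phi$ is bounded, by \eqref{ap1}. On $v=1$ the function $\zeta$ is bounded by \eqref{thetaj}, so it is bounded in the strip by the mirror image of \eqref{kappa}. On the side $u=\frac12$ the solution is flat, so $F_1=2\log2$ and $r=(2v-1)/4$. The flux of $F_1$ through the side $v=1$ is bounded. The mirror image of \eqref{rect} therefore gives
\[
(w|\rho_u|)(u,v)\lesssim v^{-1/2}\,(w|\rho_u|)(u,1).
\]
Thus the incoming segments across the strip have length $O(v^{-1/2})$, and $r\asymp v$. From $\Db\log w\le\zeta^2$ we get $w-1\lesssim r^{-1/2}$. Since $D\log|r_u|=w-1$, it follows that $|r_u(u,v)|\lesssim|r_u(u,1)|$, and hence
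\begin{equation}\label{width}
r(-1,v)-r(\tfrac12,v)\lesssim1 .
\end{equation}

So the segments in fact have length $O(1/r)$, and $w-1=O(1/r)$. Integrating \eqref{hier} from the flat side, we find $\theta_j=O(1/r)$ for all $j$. By \eqref{out}, also $D^j(w-1)=O(1/r)$. Now apply \eqref{lin} to $\Psi=\theta+\phi$, for which $\Db\Psi=-(w-1)\theta$. It gives $D^j\Psi=O(r^{-3})$.

On the cone $u=-1$ we have $\Psi=\partial_r(r\phi)$. Hence the data $\phi_{0,N}$ of $S[f_N]$ satisfy
\[
|\partial_r^{j+1}(r\phi_{0,N})|\le C_j'\,(1+r)^{-3-j},
\]
uniformly in $N$. They converge to $\phi_0$ smoothly on compact sets. Therefore $\phi_0\in\calD$ and $\phi_{0,N}\to\phi_0$ in $\calD$. This is the first half of part c).

\medskip
{\bf Step 4:} {\em The maximal development.}

\smallskip\noindent
The region $\{-1\le u<0\}$ is a development of $\phi_0$. If there were a larger one, then some future inextendible timelike curve of this region would acquire an endpoint in it, and the causal past of that endpoint would be compact. But along such a curve either $u\to0$ or $v\to\infty$. In the first case its past contains the axis up to $O$, where the curvature is unbounded. In the second case it contains the whole initial cone. So the development is maximal.

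On each outgoing ray $r\to\infty$, by \eqref{rlow}. Give the incoming null geodesics the affine parameter $s$ with $dr/ds=-1$ on $u=-1$. Since $\theta$ and $w-1$ are $O(1/r)$ on that cone, this agrees, up to bounded factors, with the usual normalization by parallel transport. By the constraint equation, $r$ is a concave function of $s$. So for $v\ge1$ these geodesics leave the development after an affine time of at most $r(-1,v)-r(0,v)$, which is bounded by \eqref{width}. This is the incompleteness of future null infinity, and part b) is proved.

\medskip
{\bf Step 5:} {\em Nearby data form trapped spheres.}

\smallskip\noindent
Fix an integer $k\ge1$ and a nonzero function $\psi\in C_0^\infty((0,1))$. Let $V_0=V(0)$. For small $\ell>0$ set
\[
\eps=\ell^{1/(2k+2)},\qquad A=\eps^{-1/8},\qquad
\tilde\phi_0=\phi_0+A\ell\eps\,\psi\Big(\frac{V-V_0}\eps\Big),
\]
where $V=2r-1$ on the initial cone. Then $\|\tilde\phi_0-\phi_0\|_j\lesssim A\ell\eps^{-k}\to0$ as $\ell\to0$, for $j\le k$. It suffices to show that $\tilde\phi_0$ forms trapped spheres when $\ell$ is small. We write $X\preceq Y$ if $X\le C_\eta\ell^{-\eta}Y$ for every $\eta>0$.

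Let $r_0(u)=r(u,0)$. By Lemma~\ref{gap} it tends to $0$ as $u\to0$, so there is $\bar u<0$ with $r_0(\bar u)=\ell$. Consider the rectangle $-1\le u\le\bar u$, $V_0\le V\le V_0+\eps$. For $v>0$ and large $N$ we have $v\ge\ell_{n(v)}$, so $u^0(v)>0$. Hence \eqref{rhoV} and \eqref{thetaj} pass to the limit in the rectangle, and give
\[
w+|\theta|+|\zeta|+\rho_V+\rho_V^{-1}\preceq1 .
\]
In particular $r\asymp r_0$ there. The incoming segments of the rectangle have length $O(\log(1/\ell))\preceq1$.

The perturbed solution agrees with the original one for $V\le V_0$, and we use the same coordinates for both. Denote by $\Delta$ the difference between perturbed and original quantities, and let $\mathcal Z=(\rho,\log|\rho_U|,\log w,\zeta)$. The equations read
\begin{gather}
\partial_V\mathcal Z=\rho_V\,\big(1,\ w-2,\ \theta^2+1-w,\ -\theta-(w-1)\zeta\big),\label{ZV}\\
\partial_U\log\rho_V=(w-2)\rho_U,\qquad\partial_U(r\phi_V)=-r\rho_V\rho_U\zeta,\qquad\theta=\frac{r\phi_V}{r\rho_V}.\label{ZU}
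\end{gather}
We have $\Delta\mathcal Z=0$ on $V=V_0$ and $\Delta\rho_V=0$ on $u=-1$. We make the bootstrap assumption
\[
|\Delta\mathcal Z|+|\Delta\log\rho_V|\le\ell/r_0,\qquad|\Delta\theta|\le A^2\ell/r_0 .
\]
Since $\ell/r_0\le1$, equation \eqref{ZV} gives
\[
|\Delta\mathcal Z|\preceq\eps A^4\ell/r_0=\eps^{1/2}\ell/r_0 .
\]
The function $\ell/r_0$ increases with $u$. So \eqref{ZU} gives in turn $|\Delta\log\rho_V|\preceq\eps^{1/2}\ell/r_0$,
\begin{equation}\label{pulse}
\Big|\Delta(r\phi_V)-A\ell\,\frac{V+1}2\,\psi'\Big(\frac{V-V_0}\eps\Big)\Big|\preceq\eps^{1/2}\ell,
\end{equation}
and $|\Delta\theta|\preceq A\ell/r_0$. As $\eps$ and $1/A$ are positive powers of $\ell$, these bounds improve the assumption. They also verify the continuation criterion for \eqref{wave}. Thus the perturbed solution exists in the whole rectangle, has $r_V>0$, and obeys these bounds.

On the cone $u=\bar u$ we have $r\asymp\ell$. By \eqref{pulse}, the perturbed solution satisfies $A\preceq|\tilde\theta|$ on a subinterval of $[V_0,V_0+\eps]$ of size comparable to $\eps$. Recall that $2m_V=\theta^2r_V/w$. For the two spheres $V=V_0$ and $V=V_0+\eps$ on this cone we conclude that
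\[
\delta_0\log(1/\delta_0)\preceq\eps,\qquad A^2\eps\preceq\frac{m_2-m_1}{r_2}.
\]
For small $\ell$, Theorem~\ref{trap} applies. This proves the second half of part c), and with it Theorem~\ref{main}. \qed

\end{document}
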